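\documentclass[a4paper]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Dis}{Dis}

\begin{document}
\title{Almost Polynomial Hardness of Coloring\\ Polylog-Colorable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\eps>0$ there is a constant $C$ for which it is quasi-NP-hard to color $(\log N)^C$-colorable $N$-vertex graphs with $2^{(\log N)^{1-\eps}}$ colors. Earlier reductions give $2^{\mathrm{poly}(\log\log N)}$ colors for such graphs. The result comes from a reduction that achieves Huang's gap of $K^{O(1)}$ versus $2^K$ in size $n^{O(K^{1+\eps})}$, where the dependence on $K$ was previously doubly exponential.
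\end{abstract}

\section{Introduction}

This paper shows that graphs of very small chromatic number are almost polynomially hard to color. The input is an $N$-vertex graph that is promised to be $K$-colorable, and the question is how many colors an efficient algorithm has to use. The classical algorithms use polynomially many. Karger, Motwani and Sudan \cite{kms} obtain $\tilde O(N^{1-3/(K+1)})$ colors, and for $K=3$ the current bound is $O(N^{0.1537})$ \cite{dkyy}.

For constant $K$, Khot \cite{khot} proved that using $K^{\Omega(\log K)}$ colors is NP-hard. Huang \cite{huang} made the gap exponential, $K$ versus $2^{\Omega(K^{1/3})}$, and Krokhin, Opr\v{s}al, Wrochna and \v{Z}ivn\'y \cite{kowz} raised it to $\binom{K}{\lfloor K/2\rfloor}-1$. Recent preprints of Fei, Minzer and Wang \cite{fmw} and of OpenAI \cite{openai} rule out any constant number of colors already for $K=3$. These results say little about the number of colors as a function of $N$, which is how the algorithms are measured. To the best of our knowledge, even for $K=\mathrm{poly}(\log N)$ no published reduction excludes more than $2^{\mathrm{poly}(\log\log N)}$ colors.

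The obstacle is the size of the underlying PCPs. In these reductions the number of colors in the completeness case is governed by the number of accepting configurations of the verifier. Khot's verifier, based on that of Samorodnitsky and Trevisan \cite{st1}, reads Hadamard codes. Its proofs are short, but for soundness $2^{-K}$ it has $2^{\Theta(\sqrt K)}$ accepting configurations. Huang uses the verifier of Chan \cite{chan}, which has only $K+1$. However, it reads long codes over an alphabet of size $2^{\Theta(K)}$. The graph is then doubly exponential in $K$, so the bound of $2^K$ colors is only polylogarithmic in $N$.

We construct a PCP with both advantages, and obtain the following theorem. We write $\chi$ for the chromatic number and $\alpha$ for the independence number. A problem is \emph{quasi-NP-hard} if 3-SAT on instances of size $n$ reduces to it deterministically in time $2^{(\log n)^{O(1)}}$.

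\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that it is quasi-NP-hard to distinguish $N$-vertex graphs with
\[
\chi(G)\le(\log N)^C\qquad\text{from those with}\qquad \alpha(G)\le N/2^{(\log N)^{1-\eps}} .
\]
In particular, it is quasi-NP-hard to color a $(\log N)^C$-colorable graph with fewer than $2^{(\log N)^{1-\eps}}$ colors.
\end{theorem}

This is a special case of a reduction that works for every $K$.

\begin{theorem}\label{thm:uniform}
For every $\eps>0$ there is a constant $C$ with the following property. Given an integer $K\ge2$ and a 3-SAT formula of size $n\ge 2$, one can construct in time $n^{CK^{1+\eps}}$ a graph $G$ on $N$ vertices, $2^K\le N\le n^{CK^{1+\eps}}$, such that $\chi(G)\le K^C$ if the formula is satisfiable and $\alpha(G)\le 2^{-K}N$ otherwise.
\end{theorem}

Graph products carry the result to larger chromatic numbers, and we show that they can be taken without randomness.

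\begin{theorem}\label{thm:product}
For all $0<a<1$ and $\eps>0$, it is quasi-NP-hard to distinguish $N$-vertex graphs with $\chi(G)\le 2^{(\log N)^{a+\eps}}$ from those with $\alpha(G)\le 2^{(\log N)^{1-a+\eps}}$.
\end{theorem}

Taking $a=1/2$, both $\chi$ and $\alpha$ are hard to approximate within $N/2^{(\log N)^{1/2+\eps}}$ under deterministic reductions. Following the $N^{1-\eps}$ bounds of \cite{hastadclique,fk}, Khot \cite{khot} obtained the factor $N/2^{(\log N)^{1-\gamma}}$ for some $\gamma>0$, and Zuckerman \cite{zuckerman} derandomized these results. Khot and Ponnuswami \cite{kp} reached the exponent $3/4+\eps$ with a randomized reduction. The exponent $1/2$ agrees with the Lasserre integrality gaps of Tulsiani \cite{tulsiani}, and an algorithm of Lovett \cite{lovett} shows that for $\alpha$ it cannot go below $1/3$.

Our verifier starts from linear equations over $\F_2$ and asks for the values of $K=\ell^d$ polynomials arranged in a $d$-dimensional grid. Correct answers form a sum of $d$ functions of one coordinate each, so there are at most $d\ell$ free bits. If the equations are far from satisfiable, the answers of any proof are almost uniformly distributed. Each dimension of the grid multiplies the number of queries by $\ell$, but multiplies the number of repetitions needed per query only by an absolute constant. Taking $\ell$ to be a large constant gives $O(\log K)$ free bits and $K^{1+\eps}$ repetitions.

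The grid is that of the hypergraph test \cite{st1,st2}, and summing independent copies of a test is the idea of Chan's direct sum. On the Hadamard code, the hypergraph test is defeated by low-degree polynomials. We avoid this by multiplying the queries, in each new dimension, by the variables of a fresh equation. The order of the relevant Gowers norm can then be lowered one step at a time by ordinary Fourier analysis, in the spirit of Peluse's degree lowering \cite{peluse}. No inverse theorem or invariance principle is needed.

We do not reach a constant number of colors: the constant $C$ in Theorem~\ref{thm:main} grows as $\eps\to0$, and we prove no superpolylogarithmic bound for $O(1)$-colorable graphs. Nor do we reach $N^{\Omega(1)}$ colors for polylog-colorable graphs.

\section{Linear Equations and PCP}

This section introduces the linear systems from which we start and the PCP built on them. The properties stated here are proved in Sections~\ref{sec:sound} and~\ref{sec:lin}. Logarithms are to base 2.

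A \emph{system} is a nonempty list of linear equations over $\F_2$, with repetitions allowed. It has \emph{width} $r$ if each equation has at most $r$ occurrences of variables. In a \emph{3-system}, each equation has the form $w_1+w_2+w_3=b$, where the variables need not be distinct.

\begin{definition}
A system is \emph{$(J,\eta)$-coverable} if there is a list of $J$ assignments such that each equation is violated by at most $\eta J$ of them. It is \emph{$\gamma$-sound} if every assignment violates at least a $\gamma$ fraction of the equations.
\end{definition}

\begin{theorem}\label{thm:lin}
There is an absolute constant $c_0$ such that, given $0<\eta\le1/2$ and a 3-SAT formula of size $n\ge2$, one can construct a 3-system in time $n^{c_0(\log 1/\eta)^{c_0}}$ with the following properties.
\begin{enumerate}
\item If the formula is satisfiable, the system is $(J,\eta)$-coverable for some $J\le\eta^{-c_0}$.
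\item Otherwise the system is $\frac1{18}$-sound.
\end{enumerate}
\end{theorem}

Fix a 3-system. Let $\cP$ be the ring of $\F_2$-valued functions on assignments, written as multilinear polynomials. A \emph{table} is a function $F:\cP\to[-1,1]$. It is \emph{folded} if $F(P+1)=-F(P)$ for all $P$. The correct table for an assignment $a$ is $F(P)=(-1)^{P(a)}$.

A \emph{literal} is one of the polynomials $0$, $1$, $w$, $w+1$, where $w$ is a variable. Let $W=\F_2^3$, with basis $e_1,e_2,e$. We view an equation $c:w_1+w_2+w_3=b$ as a map from $W$ to literals:
\[
c(0)=0,\quad c(e_1)=w_1,\quad c(e_2)=w_2,\quad c(e_1+e_2)=w_3+b,\quad c(x+e)=c(x)+1 .
\]
The literal $c(x)$ is constant exactly when $x\in\{0,e\}$. If $a$ satisfies $c$, then $x\mapsto c(x)(a)$ is linear. For $P,P'\in\cP$ and a literal $p$, put
\[
\Sel(P,P';p)=P+(P+P')\,p .
\]
This equals $P$ when $p=0$ and $P'$ when $p=1$.

\begin{definition}\label{def:cube}
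For $j\ge1$ we define a distribution $\cD_j$ on \emph{cubes}, that is, on maps $\Gamma:\F_2^j\to\cP$. A sample of $\cD_1$ is $\Gamma(b)=b+b_0$ for a uniform bit $b_0$. To sample $\Gamma'$ from $\cD_{j+1}$, choose independently $\Gamma\sim\cD_j$, a uniform equation $c$ and a uniform affine map $A:\F_2^2\to W$, and set
\[
\Gamma'(\omega,\tau)=\Sel\bigl(\Gamma(\omega,0),\Gamma(\omega,1);\,c(A(\tau))\bigr),\qquad \omega\in\F_2^{j-1},\ \tau\in\F_2^2 .
\]
\end{definition}

A sample of $\cD_j$ uses $j-1$ equations, and its values have at most $5^j$ monomials. Two further properties follow by induction on $j$.
\begin{enumerate}
\item[(a)] For each $\omega_0\in\F_2^j$, the cube $\Gamma(\cdot+\omega_0)$ has the same distribution as $\Gamma$. In the inductive step, a translation of $\tau$ is absorbed by $A$ and a translation of $\omega$ by $\Gamma$.
\item[(b)] If $a$ satisfies the equations used for $\Gamma$, then $\omega\mapsto\Gamma(\omega)(a)$ is affine. Indeed, if $\Gamma(\omega,b)(a)=L(\omega)+sb$ with $L$ affine and $s\in\F_2$, then $\Gamma'(\omega,\tau)(a)=L(\omega)+s\cdot c(A(\tau))(a)$.
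\end{enumerate}

By (b), for $j\ge2$ the product of a correct table over a cube, or over a sum of cubes, is $1$ whenever the equations used are satisfied. Our main lemma says that in a sound system this product is almost unbiased for all folded tables.

\begin{lemma}\label{lem:xor}
Let the 3-system be $\gamma$-sound, and put $\theta=\gamma/4096$ and $\kappa_j=(\theta/32)^{j-1}$. Let $j\ge2$ and $k\ge0$, and let $\Gamma_1,\dots,\Gamma_k\sim\cD_j$ be independent. For all folded tables $(F_\omega)_{\omega\in\F_2^j}$,
\[
\Bigl|\,\E\prod_{\omega\in\F_2^j}F_\omega\Bigl(\sum_{i=1}^k\Gamma_i(\omega)\Bigr)\Bigr|\le \exp(-\kappa_jk).
\]
\end{lemma}

We can now describe the verifier. Call an array $y\in\F_2^{[\ell]^d}$ \emph{additive} if $y_z=u_1(z_1)+\dots+u_d(z_d)$ for some functions $u_j:[\ell]\to\F_2$. The additive arrays form a subspace $\cA$ with $|\cA|\le2^{d\ell}$.

\begin{definition}\label{def:pcp}
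Let $\ell,d\ge2$ and $k=2^{24d}\ell^d$. The proof contains a folded table $F_z:\cP\to\{-1,1\}$ for each cell $z\in[\ell]^d$. The verifier proceeds as follows.
\begin{enumerate}
\item Choose independent cubes $\Gamma_1,\dots,\Gamma_k\sim\cD_d$, and independent uniform vectors $b_{j,t}\in\F_2^k$ for $j\in[d]$ and $t\in[\ell]$.
\item For each cell $z$, read $F_z(Q_z)$, where
\[
Q_z=\sum_{i=1}^k\Gamma_i\bigl(b_{1,z_1}(i),\dots,b_{d,z_d}(i)\bigr).
\]
\item Accept if there is $y\in\cA$ with $F_z(Q_z)=(-1)^{y_z}$ for all $z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:pcp}
The verifier of Definition~\ref{def:pcp} has the following properties.
\begin{enumerate}
\item If an assignment $a$ satisfies the $k(d-1)$ equations used for the cubes, then the array $(Q_z(a))_z$ is additive.
\item If the system is $\frac1{18}$-sound, then for every proof and every $y\in\F_2^{[\ell]^d}$,
\[
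\Pr\bigl[F_z(Q_z)=(-1)^{y_z}\text{ for all }z\bigr]\le 2^{1-\ell^d}.
\]
\end{enumerate}
\end{theorem}

\section{Hardness of Coloring}

Here we derive the three theorems of the introduction from Theorems~\ref{thm:lin} and~\ref{thm:pcp}. We use the FGLSS graph \cite{fglss} of the verifier. As in \cite{fk,khot,huang}, we color it by covering its vertices with the independent sets of several correct proofs.

The vertices of the graph $G$ are the pairs $(\rho,y)$, where $\rho$ is an outcome of the verifier's random choices and $y\in\cA$. All these choices are uniform, so no weights are needed. Two vertices $(\rho,y)$ and $(\rho',y')$ are adjacent if, for some cell $z$,
\[
Q_z(\rho)+y_z=Q_z(\rho')+y'_z+1\qquad\text{in }\cP .
\]
There are no loops. If the system has $M$ equations, the number of vertices is
\begin{equation}\label{eq:size}
N=|\cA|\cdot\bigl(2\,(2^9M)^{d-1}\bigr)^k\cdot2^{kd\ell}.
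\end{equation}

\begin{lemma}\label{lem:graph}
If the system is $(J,\frac1{kd})$-coverable, then $\chi(G)\le J\cdot2^{d\ell}$. If it is $\frac1{18}$-sound, then $\alpha(G)\le2^{1-\ell^d}N$.
\end{lemma}

\begin{proof}
Consider a vertex $(\rho,y)$ in the first case. At most $k(d-1)J/(kd)<J$ assignments in the list violate an equation used by $\rho$. Choose an assignment $a$ in the list that violates none. Give the vertex the color consisting of $a$ and the array $(Q_z(\rho)(a)+y_z)_z$, which lies in $\cA$ by Theorem~\ref{thm:pcp}. If two vertices have the same color, then in every cell their polynomials $Q_z+y_z$ agree at $a$. These polynomials cannot differ by the constant $1$, so the coloring is proper.

In the second case, let $I$ be an independent set. For each $z$, the polynomials $Q_z(\rho)+y_z$ with $(\rho,y)\in I$ contain no pair $P,P+1$. So there is a folded table $F_z:\cP\to\{-1,1\}$ equal to $1$ on all of them. Then $F_z(Q_z(\rho))=(-1)^{y_z}$ for all $z$ and all $(\rho,y)\in I$. By Theorem~\ref{thm:pcp}, for each $y$ at most a $2^{1-\ell^d}$ fraction of the outcomes $\rho$ have $(\rho,y)\in I$.
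\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}.]
Implicit constants may depend on $\eps$. Let $\ell=2^{\lceil48/\eps\rceil}$, and let $d\ge2$ be the least integer with $\ell^d>K$. Then $\ell^d=O(K)$, $d=O(\log K)$, and
\[
k=2^{24d}\ell^d\le(\ell^d)^{1+\eps/2}=O(K^{1+\eps/2}).
\]
Apply Theorem~\ref{thm:lin} with $\eta=1/(kd)$. This gives $J=K^{O(1)}$ and $\log M=O((\log K)^{c_0}\log n)$. Since $\ell$ is a constant, also $2^{d\ell}=K^{O(1)}$. By Lemma~\ref{lem:graph}, $\chi(G)\le K^{O(1)}$ for a satisfiable formula, and $\alpha(G)\le2^{-K}N$ otherwise. By \eqref{eq:size},
\[
K\le k\le\log N=O\bigl(kd(\ell+\log M)\bigr)=O(K^{1+\eps}\log n).
\]
Each query has at most $5^dk$ monomials, so $G$ can be computed from the system in time polynomial in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
We may assume $\eps<1$. Apply Theorem~\ref{thm:uniform} with $\eps/3$ and $K=\lceil(\log n)^{3/\eps}\rceil$. The running time is quasi-polynomial. For large $n$ we have $K\le\log N\le CK^{1+2\eps/3}\le K^{1+\eps}$. Hence $(\log N)^{1-\eps}\le K\le\log N$, and the theorem follows.
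\end{proof}

For Theorem~\ref{thm:product} we take an explicit induced subgraph of a power of $G$. It is selected by two tools. The first is Zuckerman's disperser.

\begin{theorem}[\cite{zuckerman}]\label{thm:disperser}
For every $\delta>0$ there is $c>0$ such that the following holds for all large $n_1$ and all $1\le\sigma\le cn_1$. There is an efficiently computable map $\Dis:\{0,1\}^{n_1}\times[t]\to\{0,1\}^m$ with $t\le n_1/(c\sigma)$ and $m\ge cn_1$, such that $|\Dis(X\times[t])|\ge2^{m-\sigma}$ whenever $|X|\ge2^{\delta n_1}$.
\end{theorem}

The second is list recovery of folded Reed--Solomon codes, due to Guruswami and Rudra \cite{gr}. Codes of this family were used as condensers in \cite{guv}. Our parameters are unusual, so we repeat the argument of \cite{gr}.

\begin{lemma}\label{lem:frs}
Let $r,s,h,D$ be positive integers with $8hD\le rs$. Let $q>2rs^2$ be a prime and $g$ a generator of $\F_q^*$. For $\psi\in\F_q[X]$ and $0\le j<r$, put
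\[
B_j(\psi)=\bigl(\psi(g^{2sj+i})\bigr)_{0\le i<2s}.
\]
If $S_0,\dots,S_{r-1}\subseteq\F_q^{2s}$ have size at most $h^s$, then at most $q^s$ polynomials $\psi$ of degree at most $D$ satisfy $B_j(\psi)\in S_j$ for all $j$.
\end{lemma}

\begin{proof}
Consider the points $(g^{2sj+i},v_i,\dots,v_{i+s-1})\in\F_q^{s+1}$ with $0\le j<r$, $0\le i<s$ and $v\in S_j$. Vanishing with multiplicity $s$ at all of them imposes at most $rsh^s(2s)^{s+1}/(s+1)!$ linear conditions on a polynomial $\Phi(X,Y_1,\dots,Y_s)$. Give $X$ weight $1$ and each $Y_i$ weight $D$. By comparison with the volume of a simplex, there are at least $(rs^2)^{s+1}/((s+1)!\,D^s)$ monomials of weight less than $rs^2$. The ratio of monomials to conditions is at least $8^s/2^{s+1}>1$. So some nonzero $\Phi$ of weight less than $rs^2$ meets all the conditions.

For $\psi$ as in the statement, $\Phi(X,\psi(X),\psi(gX),\dots,\psi(g^{s-1}X))$ has degree less than $rs^2$ and has $rs$ distinct roots of multiplicity at least $s$. It is therefore zero.

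The polynomial $E=X^{q-1}-g$ is irreducible, and $\psi(gX)\equiv\psi(X)^q \pmod E$. Divide $\Phi$ by the largest power of $E$ that divides it, reduce modulo $E$, and substitute $Y_i=Z^{q^{i-1}}$. Since $\Phi$ has degree less than $q$ in each $Y_i$, the result is a nonzero polynomial in $Z$ of degree less than $q^s$ over the field $\F_q[X]/(E)$. Each $\psi$ is a root, and distinct $\psi$ give distinct roots because $D<q-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}.]
Put $\zeta=\eps/4$, and assume that $n$ is large. Apply Theorem~\ref{thm:uniform} with $\zeta/2$ and $K=\lceil(\log n)^{2/\zeta}\rceil$. This gives a graph $G_0$ on $N_0$ vertices with $\log N_0=O(K^{1+\zeta})$. Set
\[
r=\lceil K^{a/(1-a)}\rceil,\qquad s=\lceil K^{1+2\zeta}\rceil,\qquad h=\lceil K^{\zeta}\rceil,\qquad D=\lfloor rs/(8h)\rfloor .
\]
Take a prime $q\in(2rs^2,4rs^2]$, let $n_1=\lceil2s\log q\rceil$, and embed $\F_q^{2s}$ in $\{0,1\}^{n_1}$. Since $q=K^{O(1)}$, there is a constant $\delta>0$ with $2^{\delta n_1}\le h^s$. Take the disperser for $\delta$ and $\sigma=K/2$. It has $t=O(K^{2\zeta}\log K)$ and $2^m\ge N_0$. Fix a map $\nu$ from $\{0,1\}^m$ to the vertices of $G_0$ whose fibers have size at most $2^{m+1}/N_0$.

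The vertices of $G$ are the polynomials over $\F_q$ of degree at most $D$. To $\psi$ we attach the $rt$ vertices $\nu(\Dis(B_j(\psi),i))$ of $G_0$, indexed by $(j,i)$. Two polynomials are adjacent if for some $(j,i)$ their attached vertices are adjacent in $G_0$. The construction takes quasi-polynomial time. The number $N=q^{D+1}$ of vertices satisfies $\log N\ge rs/(8h)\ge rK$, so $K\le(\log N)^{1-a}$.

If the formula is satisfiable, then $\chi(G)\le\chi(G_0)^{rt}$, and
\[
\log\chi(G)\le rtC\log K\le K^{a/(1-a)+3\zeta}\le(\log N)^{a+\eps}.
\]
Otherwise let $I$ be independent in $G$, and put $S_j=\{B_j(\psi):\psi\in I\}$. The set $\nu(\Dis(S_j\times[t]))$ is a union of $t$ independent sets of $G_0$. So $\Dis(S_j\times[t])$ has density at most $2t\cdot2^{-K}<2^{-\sigma}$, which forces $|S_j|<2^{\delta n_1}\le h^s$. Lemma~\ref{lem:frs} gives $\log|I|\le s\log q\le K^{1+3\zeta}\le(\log N)^{1-a+\eps}$.
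\end{proof}

\section{Soundness of the PCP}\label{sec:sound}

We prove Lemma~\ref{lem:xor} and then Theorem~\ref{thm:pcp}. Throughout, the 3-system is $\gamma$-sound and $\theta=\gamma/4096$.

The first step is an inequality for a two-player game. Choose an equation $c$ and points $x,y\in W$ independently and uniformly. One player receives $c$ and answers with a linear functional $\varphi\in W^*$. The other receives the pair of literals $v=(c(x),c(x+y))$ and should answer $\varphi(y)$. For a function $\Lambda(c,\varphi)$ and $\beta\in\F_2$, define
\[
(\mathsf T\Lambda)(v,\beta)=\E\Bigl[\sum_{\varphi:\,\varphi(y)=\beta}\Lambda(c,\varphi)\Bigm|v\Bigr],\qquad
(\mathsf S\Lambda)(c)=\sum_\varphi(1-\theta)^{\varphi(e)}\Lambda(c,\varphi).
\]
The operator $\mathsf S$ discounts the answers with $\varphi(e)=1$, which are those that describe an assignment satisfying $c$. Treating a repeated game through an operator inequality that tensorizes follows Dinur and Steurer \cite{ds}. The question $(0,1)$, which can accompany every equation, serves as an anchor in the sense of \cite{bvy}; see also \cite{rr}.

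\begin{lemma}\label{lem:one}
For every nonnegative $\Lambda$,
\[
\E_v\sum_\beta(\mathsf T\Lambda)(v,\beta)^2\le\E_c\,(\mathsf S\Lambda)(c)^2 .
\]
\end{lemma}

\begin{proof}
Write $t=\mathsf T\Lambda$ and
\[
m(c)=\sum_\varphi\Lambda(c,\varphi),\qquad m_1(c)=\sum_{\varphi(e)=1}\Lambda(c,\varphi),\qquad \bar m(v)=t(v,0)+t(v,1).
\]
Then $\bar m(v)=\E[m(c)\mid v]$, so
\begin{equation}\label{eq:delta}
\Delta:=\E m(c)^2-\E\sum_\beta t(v,\beta)^2=\E\bigl(m(c)-\bar m(v)\bigr)^2+2\E t(v,0)\,t(v,1).
\end{equation}
Since $\mathsf S\Lambda=m-\theta m_1$, it suffices to prove $2\theta\E[mm_1]\le\Delta$.

Let $\mu=\E m$ and $\mu_1=\E m_1$. The question $v_*=(0,1)$ occurs exactly when $(x,y)=(0,e)$. This event has probability $1/64$ and is independent of $c$. Hence $\bar m(v_*)=\mu$ and $t(v_*,1)=\mu_1$, and \eqref{eq:delta} gives
\begin{equation}\label{eq:anchor}
\E(m-\mu)^2\le64\Delta,\qquad 2(\mu-\mu_1)\mu_1\le64\Delta .
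\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\mu\mu_1\le512\Delta/\gamma .
\end{equation}
If $\mu_1\le\mu/2$, this follows from \eqref{eq:anchor}. So assume $\mu_1>\mu/2$.

For each question $v$, let $\beta_v$ minimize $t(v,\cdot)$. Then $\beta_{v_*}=0$, and $\bar m(v)\,t(v,\beta_v)\le2t(v,0)\,t(v,1)$ for all $v$. Define an assignment by $a(w)=1+\beta_{(0,w)}$. For an equation $c:w_1+w_2+w_3=b$, put
\[
y_0=e,\qquad y_1=e_1,\qquad y_2=e_2,\qquad y_3=e_1+e_2+be,
\]
and $v_j=(0,c(y_j))$. Thus $v_0=v_*$ and $v_j=(0,w_j)$ for $j\ge1$. Let
\[
Z(c)=\sum_{j=0}^3\bar m(v_j)\sum_{\varphi(y_j)=\beta_{v_j}}\Lambda(c,\varphi),\qquad
Y(c)=\max_{0\le j\le3}|m(c)-\bar m(v_j)| .
\]
The four pairs $(0,y_j)$ are distinct values of $(x,y)$, each of probability $1/64$. By \eqref{eq:delta},
\[
\E Z\le64\E\bar m(v)\,t(v,\beta_v)\le64\Delta,\qquad \E Y^2\le64\Delta .
\]

Suppose that $a$ violates $c$. Then every $\varphi$ has $\varphi(y_j)=\beta_{v_j}$ for some $j$. Otherwise $\varphi(e)=1$ and $\varphi(y_j)=a(w_j)$ for $j\ge1$, and the identity $y_1+y_2+y_3=be$ would show that $a$ satisfies $c$. Consequently $m(c)\min_j\bar m(v_j)\le Z(c)$. This gives $m^2\le Z+mY$ at $c$, and hence $m^2\le2Z+Y^2$. Since $\mu=\bar m(v_0)\le m(c)+Y(c)$, we get
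\[
\mu^2\le4Z(c)+4Y(c)^2 .
\]
This holds for at least a $\gamma$ fraction of the equations. Averaging yields $\gamma\mu^2\le512\Delta$, which proves \eqref{eq:claim} because $\mu_1\le\mu$.

Finally, $0\le m_1\le m$, so by \eqref{eq:anchor} and \eqref{eq:claim},
\[
\E[mm_1]=\mu\mu_1+\E[(m-\mu)m_1]\le512\Delta/\gamma+32\Delta+\tfrac12\E[mm_1].
\]
Thus $\E[mm_1]\le1088\Delta/\gamma\le\Delta/(2\theta)$.
\end{proof}

Now let $G$ be a function from $k$-tuples of literals to $[-1,1]$. For a tuple $U=(c_1,\dots,c_k)$ of equations, define $G_U:W^k\to[-1,1]$ by $G_U(x)=G(c_1(x_1),\dots,c_k(x_k))$. Its Fourier coefficients are indexed by $\varphi\in(W^*)^k$. Write $|\varphi|$ for the number of $i$ with $\varphi_i(e)=1$, and put
\begin{equation}\label{eq:stab}
\Stab(G)=\E_U\sum_\varphi(1-\theta)^{|\varphi|}\widehat{G_U}(\varphi)^2=\E_{U,x,\xi}G_U(x)\,G_U(x+\xi e).
\end{equation}
Here $U$ and $x$ are uniform, the bits $\xi_i$ are independently $1$ with probability $\theta/2$, and $\xi e=(\xi_ie)_i$.

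\begin{lemma}\label{lem:u2}
For every such $G$ we have $\E_U\sum_\varphi\widehat{G_U}(\varphi)^4\le\Stab(G)^{1/2}$.
\end{lemma}

\begin{proof}
Choose $U$ and $x,y\in W^k$ uniformly, and let $V=(v_1,\dots,v_k)$ be the resulting questions to the second player. The function
\[
G_V(s)=G_U\bigl((x_i+s_iy_i)_i\bigr),\qquad s\in\F_2^k,
\]
is determined by $V$. For uniform $x,y,s$, the point $(x_i+s_iy_i)_i$ is uniform. Writing $\varphi[y]=(\varphi_i(y_i))_i$, we therefore have, for fixed $U$,
\[
\widehat{G_U}(\varphi)=\E_{x,y}(-1)^{\sum_i\varphi_i(x_i)}\,\widehat{G_V}(\varphi[y]).
\]
So $\widehat{G_U}(\varphi)^2\le\E_{x,y}\widehat{G_V}(\varphi[y])^2$. Put $\Lambda(U,\varphi)=\widehat{G_U}(\varphi)^2$. Then
\begin{align*}
\E_U\sum_\varphi\widehat{G_U}(\varphi)^4
&\le\E_V\sum_{\beta\in\F_2^k}\widehat{G_V}(\beta)^2\,(\mathsf T^{\otimes k}\Lambda)(V,\beta)\\
&\le\Bigl(\E_V\sum_\beta(\mathsf T^{\otimes k}\Lambda)(V,\beta)^2\Bigr)^{1/2},
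\end{align*}
by Cauchy--Schwarz and $\sum_\beta\widehat{G_V}(\beta)^4\le1$.

Both $\mathsf T$ and $\mathsf S$ preserve nonnegativity, and operators on different coordinates commute. So we may replace $\mathsf T$ by $\mathsf S$ in one coordinate at a time, applying Lemma~\ref{lem:one} for each fixed value of the other arguments. The last expression is thus at most $(\E_U(\mathsf S^{\otimes k}\Lambda)(U)^2)^{1/2}$. By Parseval's identity, $(\mathsf S^{\otimes k}\Lambda)(U)$ lies in $[0,1]$, and its mean is $\Stab(G)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:xor}.]
The case $k=0$ is trivial. Let $j\ge1$. We prove the bound in dimension $j+1$, assuming it in dimension $j$ for all $k$ if $j\ge2$. Index the tables as $F_{\omega,\tau}$ with $\omega\in\F_2^{j-1}$ and $\tau\in\F_2^2$. Let $\Gamma_1,\dots,\Gamma_k\sim\cD_j$ be the cubes from which the $(j+1)$-dimensional cubes are built. For fixed $\Gamma=(\Gamma_i)_i$, define
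\[
G^\tau(p_1,\dots,p_k)=\prod_{\omega\in\F_2^{j-1}}F_{\omega,\tau}\Bigl(\sum_{i}\Sel\bigl(\Gamma_i(\omega,0),\Gamma_i(\omega,1);p_i\bigr)\Bigr).
\]
A uniform affine map $\F_2^2\to W^k$ has values $x$, $x+y$, $x+y'$, $x+y+y'$ with $x,y,y'$ independent and uniform. So the expectation to be bounded equals
\[
\E_\Gamma\E_U\sum_\varphi\prod_{\tau\in\F_2^2}\widehat{G^\tau_U}(\varphi).
\]
By the inequality of arithmetic and geometric means, Lemma~\ref{lem:u2} and Jensen's inequality, its absolute value is at most
\begin{equation}\label{eq:step}
\max_\tau\Bigl(\E_\Gamma\Stab(G^\tau)\Bigr)^{1/2}.
\end{equation}

If $j=1$, then $G^\tau(p)=F_\tau(b+\sum_ip_i)$ for a bit $b$ determined by $\Gamma$. Since $F_\tau$ is folded, adding $1$ to any $p_i$ changes the sign of $G^\tau$. Hence $\Stab(G^\tau)\le(1-\theta)^k$, and \eqref{eq:step} is at most $\exp(-\theta k/2)\le\exp(-\kappa_2k)$.

If $j\ge2$, use the second expression in \eqref{eq:stab}. Let $S$ be the set of $i$ with $\xi_i=1$ and $x_i\in\{0,e\}$. Each $i$ lies in $S$ independently with probability $\theta/8$. Condition on $U$, $x$, $\xi$ and the cubes $\Gamma_i$ with $i\notin S$. For $i\in S$, the literal $c_i(x_i)$ is a constant $b_i$. The $i$-th summand is then $\Gamma_i(\omega,b_i)$ in $G^\tau_U(x)$ and $\Gamma_i(\omega,b_i+1)$ in $G^\tau_U(x+\xi e)$. Therefore
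\[
G^\tau_U(x)\,G^\tau_U(x+\xi e)=\prod_{(\omega,b)\in\F_2^j}F_{\omega,\tau}\Bigl(P_{\omega,b}+\sum_{i\in S}\Gamma_i(\omega,b+b_i)\Bigr),
\]
where the polynomials $P_{\omega,b}$ are fixed by the conditioning. The tables $P\mapsto F_{\omega,\tau}(P_{\omega,b}+P)$ are folded. By property (a), the translated cubes with $i\in S$ are independent samples of $\cD_j$. So the conditional expectation is at most $\exp(-\kappa_j|S|)$. Using $1-\exp(-\kappa_j)\ge\kappa_j/2$, we obtain
\[
\E_\Gamma\Stab(G^\tau)\le\Bigl(1-\frac\theta8\bigl(1-\exp(-\kappa_j)\bigr)\Bigr)^k\le\exp(-\theta\kappa_jk/16).
\]
Thus \eqref{eq:step} is at most $\exp(-\theta\kappa_jk/32)=\exp(-\kappa_{j+1}k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}.]
Under the assumption of the first part, each $\Gamma_i(\cdot)(a)$ is affine by property (b). So each summand of $Q_z(a)$ is additive in $z$, which proves the first part.

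For the second part, expand the indicator of the event into characters. It suffices to show that for every nonempty set $T$ of cells, the bias $B=\E\prod_{z\in T}F_z(Q_z)$ satisfies $|B|\le2^{-\ell^d}$.

Fix $z\in T$. Condition on the cubes and on all $b_{j,t}$ with $t\ne z_j$, and write $b_j=b_{j,z_j}$ for the remaining vectors. Then $F_z(Q_z)$ is a function $H(b_1,\dots,b_d)$ that depends only on the cubes. Every other factor is independent of some $b_j$. Applying Cauchy--Schwarz once for each $j$, as in \cite{bns}, removes these other factors. After averaging over the conditioning with Jensen's inequality, this gives
\[
|B|^{2^d}\le\E\prod_{\omega\in\F_2^d}H(b_1^{\omega_1},\dots,b_d^{\omega_d})
=\E\prod_{\omega\in\F_2^d}F_z\Bigl(\sum_{i}\Gamma_i\bigl(b_1^{\omega_1}(i),\dots,b_d^{\omega_d}(i)\bigr)\Bigr),
\]
where the vectors $b_j^0,b_j^1$ are independent and uniform.

Let $S$ be the set of $i$ with $b_j^0(i)\ne b_j^1(i)$ for all $j$. Each $i$ lies in $S$ independently with probability $2^{-d}$. For $i\in S$, the $i$-th summand, as a function of $\omega$, is a translate of $\Gamma_i$. Condition on all the vectors and on the cubes outside $S$, and absorb those cubes into the tables as before. Property (a) and Lemma~\ref{lem:xor} give
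\[
|B|^{2^d}\le\E\exp(-\kappa_d|S|)\le\exp(-2^{-d-1}\kappa_dk).
\]
For $\gamma=1/18$ we have $\theta/32\ge2^{-22}$, so $2^{-2d-1}\kappa_d\ge2^{-24d}$. Hence $|B|\le\exp(-2^{-24d}k)=\exp(-\ell^d)$.
\end{proof}

\section{From Label Cover to Linear Equations}\label{sec:lin}

It remains to prove Theorem~\ref{thm:lin}. A Label Cover instance is a bipartite multigraph $(U,V,E)$ with a map $\pi:[R]\to[L]$ on each edge. A labeling $A$ gives labels in $[L]$ to $U$ and labels in $[R]$ to $V$, and it satisfies the edge $(u,v)$ if $\pi(A(v))=A(u)$. The value of the instance is the largest fraction of edges that a labeling satisfies. We use the following consequence of the PCP theorem \cite{almss,as} and parallel repetition \cite{raz}.

\begin{theorem}\label{thm:lc}
For every $\sigma>0$ there are constants $L,R$ and a polynomial-time reduction from 3-SAT to Label Cover that maps satisfiable formulas to instances of value $1$, and unsatisfiable formulas to instances of value at most $\sigma$.
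\end{theorem}

We first treat constant $\eta$. The test is H{\aa}stad's \cite{hastad}, with the labels extended by a global index as in \cite{khot,huang}.

\begin{lemma}\label{lem:base}
For every constant $J\ge2$ there is a polynomial-time reduction from 3-SAT to 3-systems that maps satisfiable formulas to $(J,1/J)$-coverable systems, and unsatisfiable formulas to $\frac13$-sound systems.
\end{lemma}

\begin{proof}
Take $\sigma=1/(10J)$ in Theorem~\ref{thm:lc}. The variables describe functions $f_u:\F_2^{[L]\times[J]}\to\F_2$ and $g_v:\F_2^{[R]\times[J]}\to\F_2$ whose value flips when the all-ones vector is added to the argument. There is one variable for each complementary pair of arguments.

Choose an edge $(u,v)$, uniform $x\in\F_2^{[L]\times[J]}$ and $y\in\F_2^{[R]\times[J]}$, and a uniform $j_r\in[2J]$ for each $r\in[R]$. Let $\mu(r,j)=1$ if $j=j_r$ and $\mu(r,j)=0$ otherwise, and let $x^\pi(r,j)=x(\pi(r),j)$. For each outcome, include the equation
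\[
f_u(x)+g_v(y)+g_v(y+x^\pi+\mu)=0 .
\]
Given a labeling $A$ of value $1$, the $j$-th assignment is $f_u(x)=x(A(u),j)$ and $g_v(y)=y(A(v),j)$. The left-hand side is then $\mu(A(v),j)$, which is $1$ for at most one $j$.

Conversely, suppose that an assignment violates less than $1/3$ of the equations, and pass to $\pm1$ values. Only sets of odd size have nonzero Fourier coefficients. For $S\subseteq[R]\times[J]$, let $S_r=\{j:(r,j)\in S\}$, and let $\|S\|$ be the number of nonempty $S_r$. Let $\pi_2(S)\subseteq[L]\times[J]$ be the set of points with an odd number of preimages in $S$ under $(r,j)\mapsto(\pi(r),j)$. Fourier expansion gives
\[
\frac13\le\E_{(u,v)}\sum_S\widehat{g_v}(S)^2\,\widehat{f_u}(\pi_2(S))\prod_r\Bigl(1-\frac{|S_r|}{J}\Bigr).
\]
The square of the last product is at most $(1-1/J)^{2\|S\|}\le J/\|S\|$. By Cauchy--Schwarz,
\[
\frac1{9J}\le\E_{(u,v)}\sum_{S\ne\emptyset}\widehat{g_v}(S)^2\,\widehat{f_u}(\pi_2(S))^2\,\frac1{\|S\|}.
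\]
Let each vertex sample a set according to its squared Fourier coefficients, and then take a uniform label among those that occur in this set. If $v$ samples $S$ and $u$ samples $\pi_2(S)$, the edge is satisfied with probability at least $1/\|S\|$. So the value is at least $1/(9J)>\sigma$.
\end{proof}

To make $\eta$ small we alternate tensoring with restoring the soundness, as Khot and Ponnuswami \cite{kp} do. Here the soundness is restored by the two-dimensional case of Lemma~\ref{lem:xor}.

\begin{proof}[Proof of Theorem~\ref{thm:lin}.]
We use three operations on systems. For constant $r$ and $k$, each takes polynomial time.

\emph{Splitting} turns a system of width $r$ into a 3-system. Replace each equation $x_1+\dots+x_t=b$, $t\le r$, by the following equations in new variables $s_0,\dots,s_t$:
\[
s_0+s_0+s_0=0,\qquad s_{i-1}+x_i+s_i=0\quad(1\le i\le t),\qquad s_t+s_t+s_t=b .
\]
Repeat the first so that there are exactly $r+2$. If the $s_i$ are set to the partial sums, only the last equation can fail, and it fails exactly when the original one does. So $(J,\eta)$-coverability is preserved. If the original equation fails, one of the new ones fails, so soundness $\gamma$ becomes $\gamma/(r+2)$.

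\emph{Tensoring} turns a 3-system into a system of width $16$. Write each equation as $\lambda=0$, where $\lambda$ is a linear form in the variables and the symbol $1$. The new variables are the pairs $w\otimes w'$ of such symbols, except that $1\otimes1$ is the constant $1$. The new equations are $\lambda\otimes\lambda'=0$, for all ordered pairs of old ones. The assignment $a\otimes a'$ violates $\lambda\otimes\lambda'$ exactly when $a$ violates $\lambda$ and $a'$ violates $\lambda'$. So $(J,\eta)$ becomes $(J^2,\eta^2)$.

For the soundness of tensoring, view a new assignment as a bilinear form $X$ with $X(1,1)=1$. Then $X(1,\cdot)$ is an old assignment, so $X(1,\lambda')=1$ for at least a $\gamma$ fraction of the $\lambda'$. For each such $\lambda'$, the map $X(\cdot,\lambda')$ is an old assignment, so $X(\lambda,\lambda')=1$ for at least a $\gamma$ fraction of the $\lambda$. Thus soundness $\gamma$ becomes $\gamma^2$.

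\emph{Boosting} turns a 3-system into a system of width $4$. Its variables describe a function $f:\cP\to\F_2$ with $f(P+1)=f(P)+1$, and only the entries that occur are kept. For each outcome of $k$ independent cubes from $\cD_2$, include the equation
\[
\sum_{\omega\in\F_2^2}f\Bigl(\sum_{i=1}^k\Gamma_i(\omega)\Bigr)=0 .
\]
By property (b), $f(P)=P(a)$ satisfies this equation whenever $a$ satisfies the $k$ equations used. So $(J,\eta)$ becomes $(J,k\eta)$. By Lemma~\ref{lem:xor}, a $\gamma$-sound system becomes $\frac13$-sound as soon as $\exp(-\kappa_2k)\le1/3$.

One \emph{round} consists of tensoring, splitting, boosting and splitting again. Let $k_0$ be an absolute constant large enough for boosting when $\gamma=18^{-3}$. During a round, the soundness goes from $1/18$ through $18^{-2}$, $18^{-3}$ and $1/3$ back to $1/18$. The covering parameters go from $(J,\eta)$ to $(J^2,k_0\eta^2)$, and the size is raised to a constant power.

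Start from Lemma~\ref{lem:base} with $J_0=2k_0$, and perform $s=\lceil\log\log(1/\eta)\rceil$ rounds. For an unsatisfiable formula, the result is $\frac1{18}$-sound. For a satisfiable formula, it is $(J_0^{2^s},2^{-2^s}/k_0)$-coverable. Since $\log(1/\eta)\le2^s\le2\log(1/\eta)$, the first parameter is $\eta^{-O(1)}$ and the second is at most $\eta$. The running time is $n^{2^{O(s+1)}}$, as required.
\end{proof}

\end{document}
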